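\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title[$\Sigma^m(P_n)$]{The higher BNSR-invariants for the pure braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize every BNSR-invariant of every pure braid group by the homology of a subcomplex of the curve complex. The complement of $\Sigma^m$ is a finite union of great spheres, each involving at most $4m$ punctures, and this bound is sharp. We list the spheres for $m=2$, prove a density conjecture of Ershov and Zaremsky, and show that the complement of $\Sigma^5$ can be larger than the resonance varieties predict.
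\end{abstract}

\subjclass[2020]{20F65, 20F36}
\keywords{BNSR invariant, pure braid groups, curve complex, resonance}
\maketitle

The invariant of Bieri, Neumann and Strebel \cite{BNS} is the first term of a chain $\Sigma^1(G)\supset\Sigma^2(G)\supset\cdots$ of open subsets of the character sphere of a group $G$. The $m$-th term decides which subgroups above the commutator subgroup have type $F_m$, and a homological version $\Sigma^m(G;\Z)$ does the same for type $FP_m$ \cite{BR,Re}. The whole chain is known for few groups, the main examples being the right-angled Artin groups \cite{MMV98}.

For the pure braid group $P_n$, Koban, McCammond and Meier showed that the complement of $\Sigma^1$ consists of $\binom n3+\binom n4$ circles \cite{KMM}. Liu has recently described $\Sigma^1$ for all quasi-projective groups \cite{Liu}. Zaremsky proved that the chain for $P_n$ decreases strictly until it stabilizes at $\Sigma^{n-2}$ \cite{Za}, and this last term consists of the characters that are nonzero on the full twist $\Delta$ (see \cite{HK,EZ}). To our knowledge none of the terms in between has been computed. This article treats all of them.

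Let $n\ge3$ and $N=n+1$. A character with $\chi(\Delta)=0$ descends to the pure mapping class group of the sphere with $N$ punctures. Let $\CC_\chi$ be the subcomplex of the curve complex of this sphere spanned by the curves whose Dehn twists have positive $\chi$-value. We write $S_A\in P_n$ for the full twist on a set $A$ of strands.

\begin{mainthm}\label{A}
For all $m\ge1$ we have $\Sigma^m(P_n)=\Sigma^m(P_n;\Z)$. A class $[\chi]$ belongs to this set if and only if either $\chi(\Delta)\ne0$, or $\chi(\Delta)=0$ and $\CC_\chi$ is $(m-1)$-acyclic. The complement is a finite union of great spheres, each defined by equations of the form $\chi(S_A)=0$.
\end{mainthm}

The \emph{support} of a character killing $\Delta$ is the smallest set of punctures such that $\chi$ factors through forgetting the others. The circles of \cite{KMM} consist of the characters whose support has four points, so their theorem is the case $m=1$ of the next one.

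\begin{mainthm}\label{B}
Every character in the complement of $\Sigma^m(P_n)$ has at most $4m$ punctures in its support, and this bound is attained whenever $N\ge4m$. Forgetting the punctures outside the support does not affect membership in $\Sigma^m$.
\end{mainthm}

\begin{mainthm}\label{C}
For $n\ge4$, the complement of $\Sigma^2(P_n)$ is the union of the five-point spheres, the join spheres, the pair spheres and the matching spheres. Their dimensions are $4$, $3$, $2$ and $2$, and their total number is $\binom N5+75\binom N6+70\binom N7+35\binom N8$.
\end{mainthm}

These four families are defined in Section~\ref{sec:complement}. Along the way we prove that $\Sigma^{n-3}(P_n/Z(P_n))$ is dense in its character sphere (Corollary~\ref{dense}), as conjectured by Ershov and Zaremsky in the introduction of \cite{EZ}.

\medskip

Let $\mathcal R^{\le m}(P_n)$ be the set of classes $[\chi]$ for which the complex $(H^*(P_n;\R),\chi\cup{})$ has nonzero cohomology in some degree at most $m$. This union of resonance varieties lies in the complement of $\Sigma^m(P_n)$ \cite{PS}, and it was observed in \cite{KMM} that the two sets agree when $m=1$. Agreement for all $m$ would reduce the invariants to real linear algebra, but it fails.

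\begin{mainthm}\label{D}
The complement of $\Sigma^2(P_n)$ equals $\mathcal R^{\le2}(P_n)$. For every $n\ge8$, the complement of $\Sigma^5(P_n)$ is strictly larger than $\mathcal R^{\le5}(P_n)$.
\end{mainthm}

We do not list the spheres of Theorem~\ref{A} when $3\le m\le n-3$, and we do not know whether resonance accounts for all of them when $m$ is $3$ or $4$.

\medskip

Sections~\ref{sec:bnsr} and~\ref{sec:pure} collect background. Section~\ref{sec:curves} relates the invariants to the curve complex by complex Morse theory, a method applied to finiteness properties of K\"ahler groups in \cite{DPS,LP}. Section~\ref{sec:complement} produces characters in the complement, and Section~\ref{sec:invariant} produces characters in the invariants and finishes the first three theorems. Section~\ref{sec:resonance} proves the fourth.

\section{BNSR invariants}\label{sec:bnsr}

All groups in this section have type $F_\infty$. A \emph{character} is a homomorphism $\chi:G\to\R$. It is \emph{integral} if its image lies in $\Z$, and $[\chi]$ is the class of a nonzero character up to positive scaling. We use the invariants only through the following known properties.

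\begin{lem}[Standard facts]\label{facts}
Let $\chi$ be a nonzero character of $G$.
\begin{enumerate}
\item The sets $\Sigma^m(G)$ and $\Sigma^m(G;\Z)$ are open and invariant under automorphisms. They agree for $m=1$, and $\Sigma^m(G)=\Sigma^2(G)\cap\Sigma^m(G;\Z)$ for $m\ge2$ \cite{BR,Re}.
\item If $\chi$ is integral, then $\ker\chi$ has type $FP_m$ if and only if $[\chi]$ and $[-\chi]$ both lie in $\Sigma^m(G;\Z)$ \cite{BR}.
\item If $\chi$ is nonzero on the center, then $[\chi]\in\Sigma^m(G)$ for all $m$ \cite{MMV01}.
\item Suppose $G$ acts cocompactly on an $(m-1)$-connected complex, and the restriction of $\chi$ to each cell stabilizer $H$ is nonzero and lies in $\Sigma^m(H)$. Then $[\chi]\in\Sigma^m(G)$. If the complex is only $(m-1)$-acyclic, then $[\chi]\in\Sigma^m(G;\Z)$ \cite{Me,MMV98,MMV01}.
\item Let $\Lambda$ be the Novikov completion of $\Z G$ along $\chi$, in which $g-1$ is a unit whenever $\chi(g)\ne0$. Then $[\chi]\in\Sigma^m(G;\Z)$ if and only if $H_i(G;\Lambda)=0$ for all $i\le m$ (Sikorav; see \cite{Bi}).
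\end{enumerate}
\end{lem}

Given a field $k$, let $\K$ be an algebraic closure of $k(t)$. For an integral character $\chi$, let $\K_\chi$ be $\K$ with $g\in G$ acting as $t^{\chi(g)}$.

\begin{lem}[Twisted cohomology]\label{twisted}
If $\chi$ is integral and $[\pm\chi]\in\Sigma^m(G;\Z)$, then $H^i(G;\K_\chi)=0$ for all $i\le m$.
\end{lem}

\begin{proof}
The module $H_i(G;k[t^{\pm1}])$ is a finite sum of copies of $H_i(\ker\chi;k)$. It is finite dimensional by Lemma~\ref{facts}(2), and hence torsion over $k[t^{\pm1}]$. Extend scalars to $\K$ and dualize.
\end{proof}

\section{Pure braid groups}\label{sec:pure}

Let $\M_N$ be the moduli space of $N$ distinct labeled points $z_1,\dots,z_N$ on the Riemann sphere. Its fundamental group $G=G_N$ is the pure mapping class group, and $P_n\cong G\times\langle\Delta\rangle$. Characters with $\chi(\Delta)\ne0$ are covered by Lemma~\ref{facts}(3). For the others, the half-spaces that define the invariants of $P_n$ are those of $G$ multiplied by a line, so the invariants of $P_n$ and $G$ agree. From now on we work with $G$. Complex conjugation induces an automorphism that negates every character, so all the invariants are closed under $\chi\mapsto-\chi$.

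\begin{defn}[Characters]
A character of $G$ is a real symmetric $N\times N$ matrix $(\chi_{ij})$ with zero diagonal and zero row sums, where $\chi_{ij}=\chi(S_{ij})$ for $i<j\le n$. For $A\subset[N]=\{1,\dots,N\}$ put $\chi_A=\sum_{\{i,j\}\subset A}\chi_{ij}$. This is the value of $\chi$ on the Dehn twist about any curve that cuts off $A$. We say that $A$ is \emph{dead} if $\chi_A=0$ and \emph{living} otherwise. Writing $Aj$ for $A\cup\{j\}$, the row sums give
\begin{equation}\label{sum}
\chi_A=\chi_{[N]\setminus A}
\qquad\text{and}\qquad
\sum_{j\notin A}\chi_{Aj}=(N-|A|-2)\,\chi_A .
\end{equation}
As in \cite{KMM}, we regard the living pairs as the \emph{edges} of a graph. The support of $\chi$ is the set of indices of nonzero rows, and each of its points has at least two neighbors. A \emph{four-point character} is one supported on a set $\{i,j,k,l\}$. It takes equal values on disjoint pairs in this set, and the three values sum to zero. No nonzero character has smaller support.
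\end{defn}

The function $u_\chi=\sum_{i<j}\chi_{ij}\log|z_i-z_j|$ is well defined on $\M_N$. When $\chi$ is integral it equals $\log|f_\chi|$, where $f_\chi=\prod_{i<j}(z_i-z_j)^{\chi_{ij}}$ is a morphism $\M_N\to\C^*$ inducing $\chi$ on fundamental groups.

For $A\subset[N]$ with $|A|\ge3$, forgetting the other points gives a fiber bundle $\M_N\to\M_A$. The induced map $G\to G_A$ is a split epimorphism whose kernel has type $F$.

\begin{defn}[Fibers]
Let $X\subset[N]$ be a nonempty set whose complement $Y$ has at least three points, and let $F_X$ be a fiber of $\M_N\to\M_Y$. It is a smooth affine variety of dimension $|X|$, equal to $\M_N$ when $|Y|=3$. An \emph{$X$-set} is a set $A$ with $|A|\ge2$ and $|A\cap Y|\le1$, and an \emph{$X$-curve} is a curve that cuts off an $X$-set. The closure $\overline F_X$ in the Deligne--Mumford compactification is smooth. Its boundary is a simple normal crossing divisor with one component $D_A$ for each $X$-set $A$.
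\end{defn}

\begin{rem}[Faces]\label{faces}
The real oriented blow-up of $\overline F_X$ along its boundary is a compact manifold with corners $\widehat F_X$. Its universal cover is contractible and has one boundary face for each $X$-curve. A family of faces meets exactly when the curves are disjoint, and the intersection is then contractible. For $|Y|=3$ this is Harvey's bordification of Teichm\"uller space \cite{Ha}, \cite[Ch.~XV]{ACG}. In general, delete from that bordification the faces of all other curves. What remains is a bundle over the contractible Teichm\"uller space of $Y$, and its fiber is the universal cover of $\widehat F_X$.
\end{rem}

\section{Curves}\label{sec:curves}

Let $\CC^X_\chi$ be the subcomplex of $\CC_\chi$ spanned by its $X$-curves. Simplices are always families of disjoint curves, so these complexes are discrete when $N=4$.

\begin{lem}[Actions]\label{action}
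If $\CC^X_\chi$ is $(m-1)$-connected then $[\chi]\in\Sigma^m(G)$. If it is $(m-1)$-acyclic then $[\chi]\in\Sigma^m(G;\Z)$.
\end{lem}

\begin{proof}
The group $G$ acts cocompactly. The stabilizer of a simplex has type $F$ by Remark~\ref{faces}. It fixes each curve of the simplex, so the twists about these curves are central in it. Apply parts (3) and (4) of Lemma~\ref{facts}.
\end{proof}

The Morse function below is the one studied in \cite{OT}. Part (2) is analogous to a theorem of Adiprasito and Bj\"orner about geometric lattices \cite{AB}.

\begin{lem}[Sublevel sets]\label{sublevel}
Let $u$ be the restriction of $u_\chi$ to $F_X$.
\begin{enumerate}
\item For $r\ll0$, the preimage of $\{u\le r\}$ in the universal cover of $F_X$ is homotopy equivalent to $\CC^X_\chi$.
\item If every $X$-set is living, then $\CC^X_\chi$ is $(|X|-2)$-connected.
\end{enumerate}
\end{lem}

\begin{proof}
A Hermitian metric on the logarithmic tangent bundle of $\overline F_X$ restricts to a complete metric on $F_X$. The form $\omega_\chi=\sum_{i<j}\chi_{ij}\,d\log(z_i-z_j)$ is a holomorphic section of the dual bundle, with real part $du$ and residue $\chi_A$ along $D_A$. Its zero set $Z\subset\overline F_X$ is compact and misses $D_A$ whenever $A$ is living. Thus $u$ is bounded near $Z$, while $|du|$ is bounded away from zero outside any neighborhood of $Z$. By the gradient flow, the inclusions among the sets $\{u\le r\}$ with $r\ll0$ are homotopy equivalences.

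Using collars, identify $F_X$ with the space of pairs $(x,s)$, where $x\in\widehat F_X$ and $s=(s_A)$ is a nonnegative vector such that $s_A>0$ only if $x$ lies on the face over $D_A$. We may arrange that $s_A$ differs from $-\log\operatorname{dist}(\cdot,D_A)$ by a bounded amount, distance being measured in $\overline F_X$. Then $u+\ell$ is bounded, where $\ell=\sum\chi_As_A$. Rescaling $s$ shows that the inclusions among the sets $\{\ell\ge r\}$ with $r>0$ are homotopy equivalences. These sets are interleaved with the low sublevel sets of $u$, so the inclusions between the two families are homotopy equivalences too.

Now shrink to zero each $s_A$ with $\chi_A\le0$, and then rescale to make $\ell=1$. This retracts $\{\ell\ge1\}$ onto a union of products of a face and a simplex. Its preimage in the universal cover projects to $\CC^X_\chi$, and the fiber over a point in an open simplex is the corresponding intersection of faces. By Remark~\ref{faces} the projection is a homotopy equivalence. This proves (1).

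In case (2), $Z$ is a compact subvariety of the affine variety $F_X$, so it is finite. The logarithmic differentials of cross-ratios span every cotangent space of $F_X$. By Sard's theorem, the zeros of $\omega_\chi$ are therefore nondegenerate for $\chi$ outside a proper algebraic subset. After a perturbation that changes no signs, $u$ is a Morse function with $|du|$ bounded away from zero off a compact set. It is pluriharmonic, so every critical point has index $|X|$. Hence $F_X$ is obtained up to homotopy from a low sublevel set by attaching $|X|$-cells. As its universal cover is contractible, (2) follows from (1).
\end{proof}

The next corollary is our main source of characters in the invariants. For the cohomology of complex rank one local systems, a criterion of this shape is due to Xie \cite{Xi}, refining \cite{CDO}.

\begin{cor}[Perturbation]\label{perturb}
Let $|X|\ge2$. If there is a character $\psi$ with $\psi_A<0$ for every $X$-set $A$ that is dead for $\chi$, then $[\chi]\in\Sigma^{|X|-1}(G)$.
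\end{cor}

\begin{proof}
For small $\epsilon>0$ every $X$-set is living for $\chi+\epsilon\psi$, and $\CC^X_{\chi+\epsilon\psi}=\CC^X_\chi$. Apply Lemmas~\ref{sublevel}(2) and~\ref{action}.
\end{proof}

Taking $|X|=N-3$ proves the conjecture of Ershov and Zaremsky.

\begin{cor}[Density]\label{dense}
If $\chi_A\ne0$ whenever $2\le|A|\le N-2$, then $[\chi]\in\Sigma^{n-3}(G)$. In particular $\Sigma^{n-3}(P_n/Z(P_n))$ is dense.
\end{cor}

\begin{thm}[Positive curves]\label{criterion}
We have $[\chi]\in\Sigma^m(G;\Z)$ if and only if $\CC_\chi$ is $(m-1)$-acyclic.
\end{thm}

\begin{proof}
One direction is Lemma~\ref{action}. Suppose $[\chi]\in\Sigma^m(G;\Z)$. The characters having the same sign as $\chi$ on every set form an open cone in a rational subspace. By openness we may thus assume that $\chi$ maps onto $\Z$. Then $H=\ker\chi$ has type $FP_m$.

The morphism $f_\chi$ is a fiber bundle over the complement of a finite subset of $\C^*$ \cite{Ve}. After a rotation, this subset misses the positive real axis. Let $h=\log f_\chi$ on the universal cover $\widetilde\M$ of $\M_N$, fix $r\ll0$, and put
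\[
U=\{\operatorname{Re}h\le r\}\cup\{\operatorname{Im}h\in2\pi\Z\},\qquad
U_j=U\cup\{2\pi j\le\operatorname{Im}h\le2\pi(j+1)\}.
\]
The set $U$ is the preimage of a contractible subset of $\C$, over a neighborhood of which $h$ is a bundle. So $U\simeq\CC_\chi$ by Lemma~\ref{sublevel}. Also $U/H$ is homotopy equivalent to a general fiber of $f_\chi$, and hence to a nonempty finite complex. Excision gives
\[
\widetilde H_{i-1}(U)\cong H_i(\widetilde\M,U)\cong\bigoplus_{j\in\Z}H_i(U_j,U).
\]
The summands are $\Z H$-submodules permuted transitively by $G$. Therefore $\widetilde H_{i-1}(U)$ is either zero or not finitely generated over $\Z H$.

If $U$ is $(i-2)$-acyclic and $i\le m$, the finite model of $U/H$ gives a partial resolution $C_{i-1}\to\dots\to C_0\to\Z$ by finitely generated free $\Z H$-modules. Since $H$ has type $FP_i$, the $(i-1)$-cycles are finitely generated by Schanuel's lemma. So $\widetilde H_{i-1}(U)=0$, and induction on $i$ finishes the proof.
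\end{proof}

Membership thus depends only on the signs of the numbers $\chi_A$. In fact it depends only on which of them vanish.

\begin{thm}[Great spheres]\label{spheres}
If two nonzero characters have the same dead sets, then both or neither lie in $\Sigma^m(G;\Z)$. The complement of $\Sigma^m(G;\Z)$ is a finite union of great spheres defined by equations $\chi_A=0$.
\end{thm}

\begin{proof}
The second statement follows from the first because the complement is closed. Let $\chi$ and $\chi'$ have the same dead sets. By Theorem~\ref{criterion} we may take them integral, and by symmetry we may assume that they are linearly independent. For coprime integers $p,q$ let $\psi=p\chi+q\chi'$. It has the signs of $\chi$ when $p\gg q=1$, and those of $\chi'$ when $q\gg p=1$. So it suffices to show that the set of degrees in which $\widetilde H_*(\CC_\psi)$ is nonzero is the same for all but finitely many $(p,q)$.

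Let $\pi:\widetilde\M\to T=(\C^*)^2$ be the covering map followed by $(f_\chi,f_{\chi'})$, and let $\mathcal G=R\pi_!\Z$. By \cite{Ve}, the cohomology sheaves of $\mathcal G$ are locally constant along an algebraic Whitney stratification of $T$ with connected strata. Let $E$ be the union of the strata of dimension at most one, and put $g(x,y)=x^py^q$. For small $\epsilon>0$, Lemma~\ref{sublevel} and Alexander duality give
\begin{equation}\label{dual}
\widetilde H_{i-1}(\CC_\psi)\cong H_i(\widetilde\M,\{|f_\psi|<\epsilon\})\cong H_c^{2(N-3)-i}(\{|g|\ge\epsilon\};\mathcal G).
\end{equation}

After discarding finitely many $(p,q)$, the following hold.
\begin{itemize}
\item The map $g:E\to\C^*$ is proper. Indeed, at each end of $E$ the orders of $x$ and $y$ are not both zero.
\item At each point stratum, $dg$ annihilates no limiting tangent line of $E$.
\item On a curve stratum, the critical points of $g$ are the points where the logarithmic Gauss map takes the value $[p:q]$. There are none if that map is constant. Otherwise there is at least one, and all are nondegenerate.
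\end{itemize}
Join the critical values of $g$ to infinity by disjoint closed strips, each containing its critical value in its interior. The rest of $\{|w|\ge\epsilon\}\subset\C^*$ is a half-open annulus, on which a local system has no compactly supported cohomology. So the right side of \eqref{dual} is the direct sum of the vanishing cycle groups of $Rg_!\mathcal G$. Since $g$ is a trivial $\C^*$-bundle and is proper on $E$, the ends of its fibers contribute nothing. We obtain the direct sum of the local Morse groups of $\mathcal G$ at the stratified critical points of $g$.

At a nondegenerate critical point on a complex stratum $S$, the local Morse group is the normal Morse group of $S$ shifted by $\dim S$, and this depends only on $S$. See \cite[Part~II]{GM} and, for sheaves with no finiteness condition on the stalks, \cite[Ch.~5]{Sc}. The set of strata that contain a critical point does not depend on $(p,q)$, which proves the claim.
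\end{proof}

\section{Characters in the complement}\label{sec:complement}

A \emph{bisection} of a six-point set is a partition into two triples. A character supported on the set takes the same value on both triples. The ten values so obtained sum to zero, and by \eqref{sum} the sum over the four bisections that do not separate a pair $e$ is $2\chi_e$. As the characters form a space of dimension $9$, they correspond bijectively to the functions on bisections with sum zero.

\begin{defn}[Four families]\label{families}\leavevmode
\begin{enumerate}
\item A \emph{five-point sphere} consists of the characters supported in a given set of five points.
\item A \emph{join sphere} consists of the sums of four-point characters on two given sets $A$ and $A'$ with $|A\cap A'|\le2$.
\item Given six points and a pair among them, a \emph{pair sphere} consists of the characters supported in these points that kill the six bisections separating the pair.
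\item Given three disjoint pairs, a \emph{matching sphere} consists of the characters supported in their union that kill each pair and the four bisections separating all three.
\end{enumerate}
The dimensions are $4$, $3$, $2$ and $2$. A set of six, seven or eight points is the union $A\cup A'$ for $45$, $70$ or $35$ join spheres respectively. A set of six points also carries $15$ pair spheres and $15$ matching spheres.
\end{defn}

\begin{lem}[Retracts]\label{retracts}
Let $\chi$ be integral. If its support has at most five points, or if it lies on a join sphere, then $H^i(G;\K_\chi)\ne0$ for some $i\le2$. If it is a sum of $m$ four-point characters with disjoint supports, the same holds for some $i\le m$.
\end{lem}

\begin{proof}
It is enough to factor $\chi$ through a retract of $G$ whose classifying space is finite, has the appropriate dimension, and has nonzero Euler characteristic. In the first case use the rank two free group $G_4$, or the group $G_5$, which has dimension $2$ and Euler characteristic $2$.

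For a join sphere, choose disjoint triples $B\subset A$ and $B'\subset A'$ with $|B\cap A'|\le1$ and $|B'\cap A|\le1$, and enclose them in disjoint discs containing no other punctures. The resulting map $P_3\times P_3\to G\to G_A\times G_{A'}$ is a product of two copies of the split epimorphism $P_3\to G_4$. So $G_4\times G_4$ is a retract. In the same way, $m$ disjoint supports give the retract $(G_4)^m$.
\end{proof}

The other two families come from the monodromy of the hypergeometric equation.

\begin{defn}[Hypergeometric representations]
Let $Y=\{y_0,y_1,y_2,y_3\}$, let $x$ be a fifth point, and let $v\in\Z^3$. Define a character $\chi=\chi^{x,v}$ by
\[
\chi_{y_0y_k}=-v_k,\quad \chi_{y_iy_j}=v_k,\quad \chi_{xy_0}=v_1+v_2+v_3,\quad \chi_{xy_k}=v_k-v_i-v_j,
\]
where $\{i,j,k\}=\{1,2,3\}$. If $v\ne0$, the fiber of $\M_5\to\M_Y$ has cohomology with coefficients in $\K_\chi$ only in degree one. This is a two-dimensional representation $V_v$ of $G_Y$. We call $v$ \emph{regular} if none of the numbers $v_1\pm v_2\pm v_3$ is zero.
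\end{defn}

\begin{lem}[Rigidity]\label{rigid}
The group $G_Y$ is generated by twists $T_1,T_2,T_3$ with product $1$, and $T_k$ has eigenvalues $t^{v_k}$ and $t^{-v_k}$ on $V_v$. If $v$ is regular, then $V_v$ is an irreducible representation into $SL_2(\K)$ that depends only on $(|v_1|,|v_2|,|v_3|)$.
\end{lem}

\begin{proof}
The generators come from the lantern relation, with the curve of $T_k$ cutting off $\{y_0,y_k\}$. This curve divides the fiber into two pairs of pants, each of Euler characteristic $-1$. On their cohomology $T_k$ acts by the scalars attached to the sets $\{y_0,y_k\}$ and $\{x,y_0,y_k\}$, whose values are $-v_k$ and $v_k$. The Mayer--Vietoris sequence gives the eigenvalues. A common eigenvector would force $t^{\pm v_1\pm v_2\pm v_3}=1$ for some choice of signs. Finally, an irreducible pair $T_1,T_2$ in $SL_2(\K)$ is determined up to conjugacy by the traces of $T_1$, $T_2$ and $T_1T_2$.
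\end{proof}

For a partition $\pi$ of a finite set, let $O_\pi=\bigotimes_{B\in\pi}H^{|B|-1}(\operatorname{Conf}_B(\C);\K)$, where $\operatorname{Conf}_B(\C)$ is the space of configurations labeled by $B$.

\begin{lem}[Tensor products]\label{tensor}
Let $[N]=X\sqcup Y$ and choose $v(x)\in\Z^3$ for $x\in X$, so that $v(B)=\sum_{x\in B}v(x)$ is nonzero for every nonempty $B\subset X$. Put $\chi=\sum_x\chi^{x,v(x)}$ and $\V=H^{|X|}(F_X;\K_\chi)$. Then $H^i(G;\K_\chi)=0$ for $i<|X|$, and $H^{|X|}(G;\K_\chi)$ is the space of $G_Y$-invariants in $\V$. The representation $\V$ has a filtration with quotients
\[
\bigoplus_{|\pi|=p}\Big(O_\pi\otimes\bigotimes_{B\in\pi}V_{v(B)}\Big),\qquad 1\le p\le|X|,
\]
where $\pi$ runs over partitions of $X$. The term $\bigotimes_xV_{v(x)}$ is a subrepresentation.
\end{lem}

\begin{proof}
Let $S$ be the sphere minus $Y$. We use the Leray spectral sequence of the inclusion $j:F_X\to S^X$, as in \cite{To}. The local system extends to $S^X$ as an external tensor product. The sheaf $R^qj_*\K_\chi$ is the sum, over partitions with $|X|-q$ blocks, of $O_\pi$ tensored with the restriction of this extension to the diagonal $S^\pi$. Since $\chi^{x,v}$ is linear in $v$, the cohomology of that restriction is $\bigotimes_BV_{v(B)}$, in degree $|\pi|$. So the spectral sequence is concentrated in total degree $|X|$, and its edge $q=0$ is a subspace. All of this takes place in families over $\M_Y$. The spectral sequence of $\M_N\to\M_Y$ now gives the claims about $G$.
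\end{proof}

\begin{thm}[Characters in the complement]\label{complement}
The characters whose support has at most five points, and all the spheres of Definition~\ref{families}, lie outside $\Sigma^2(G;\Z)$.
\end{thm}

\begin{proof}
By Lemma~\ref{twisted} and openness, it suffices to find nonzero twisted cohomology in degree at most $2$ for a dense set of integral classes on each sphere. Lemma~\ref{retracts} leaves only the pair and matching spheres, and by passing to a retract we may assume $N=6$.

Let $\chi=\chi^{x,v}+\chi^{x',v'}$. Its values on $\{x,y_0,y_k\}$ and $\{x',y_0,y_k\}$ are $\pm(v_k-v'_k)$. The choice $v'=v$ therefore parametrizes the pair sphere of $\{x,x'\}$. The choice $v'=(-v_1,v_2,v_3)$ parametrizes the matching sphere of $\{x,x'\}$, $\{y_0,y_1\}$ and $\{y_2,y_3\}$. In both cases take $v$ regular with $v+v'\ne0$. Then $V_{v'}\cong V_v\cong V_v^*$ by Lemma~\ref{rigid}, so $V_v\otimes V_{v'}$ has a nonzero invariant. Lemma~\ref{tensor} gives $H^2(G;\K_\chi)\ne0$.
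\end{proof}

\section{Characters in the invariant}\label{sec:invariant}

We first show that all remaining characters lie in $\Sigma^2(G)$. Two points $j,k$ of the support form an \emph{ear} if rows $j$ and $k$ of $\chi$ agree with those of some four-point character. An ear has only two neighbors outside itself, and if $\chi_{jk}=0$ then its two rows are negatives of each other.

\begin{lem}[Edge test]\label{test}
Let $N\ge6$, let $e$ be an edge, and let $j,k\notin e$ be distinct points of the support that do not form an ear. If $ej$, $ek$ and $ejk$ are all living, then $[\chi]\in\Sigma^2(G)$.
\end{lem}

\begin{proof}
Pick $i\in e$ and let $X=\{i,j,k\}$. Suppose that Corollary~\ref{perturb} does not apply. By Gordan's theorem of the alternative there are numbers $c_A\ge0$, not all zero and supported on dead $X$-sets, with $\sum c_A\psi_A=0$ for every character $\psi$. Characters are cut out by the row sums, so there are real numbers $d_r$ with
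\[
\sum_{A\supset\{r,s\}}c_A=d_r+d_s\qquad\text{for all }r\ne s .
\]
No $X$-set contains two points outside $X$, so $d$ vanishes outside $X$. No dead $X$-set contains $e$, so $d_i=0$. Hence each $A$ with $c_A>0$ has at most one point besides $j$ and $k$. For $w\ne j,k$ we get
\[
c_{jw}+c_{jkw}=d_j,\qquad c_{kw}+c_{jkw}=d_k,\qquad c_{jk}+\sum_wc_{jkw}=d_j+d_k .
\]
Say $d_j\ge d_k$, so that $d_j>0$. The point $j$ has a neighbor $p\ne k$, and then $d_j=c_{jkp}\le d_k$. Thus $d_j=d_k$, and $c_{jkw}=d_j$ for every $w\ne j,k$ adjacent to $j$ or $k$. So there are at most two such points $w$, and each has $\chi_{jkw}=0$. If $p$ were the only one, the row sums would give $\chi_{jkp}=\chi_{jp}\ne0$. Hence there are two, $p$ and $q$, and the row sums give $\chi_{kp}=\chi_{jq}$ and $\chi_{kq}=\chi_{jp}$. This makes $\{j,k\}$ an ear, a contradiction.
\end{proof}

The next three lemmas are statements about matrices. In them we delete the zero rows and columns, so that $\chi$ has support $[N]$. We assume that $N\ge6$ and that the test never applies:
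\begin{equation}\tag{$*$}
\chi_{ej}\,\chi_{ek}\,\chi_{ejk}=0\quad\text{for every edge $e$ and every non-ear $\{j,k\}$ disjoint from $e$.}
\end{equation}

\begin{lem}[An ear]\label{ear}
If $\chi$ has an ear, then it lies on a join sphere.
\end{lem}

\begin{proof}
Write $\chi=\chi^0+\chi'$, where $\chi^0$ has support $\{1,2,p,q\}$ and the support of $\chi'$ misses $1$ and $2$. Let $W$ be the set of the other $N-4$ points. Exchanging $1$ and $2$ if necessary, $\alpha=\chi_{1p}=\chi_{2q}$ is nonzero. We assume that $\chi'$ is not a four-point character, so that $N\ge7$, and derive a contradiction.

Suppose $W$ contains no edge. Then $\chi_{wp}=-\chi_{wq}\ne0$ for all $w\in W$. Choose $j,k\in W$ such that $\chi_{jp}$ and $\chi_{kp}$ have the same sign. They do not form an ear. For one of the edges $e=\{1,p\}$ and $e=\{2,q\}$, all three factors in $(*)$ have the sign of $\alpha$. This is impossible.

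So $W$ contains an edge. For $k\in W$, the pairs $\{1,k\}$ and $\{2,k\}$ are not both ears. Otherwise rows $1$ and $2$ would be equal, so $\chi_{12}=0$, and they would also be opposite. If $e\subset W$ is an edge, $k\in W\setminus e$ and $j\in\{1,2\}$, then $\chi_{ej}=\chi_e$ and $\chi_{ejk}=\chi_{ek}$. Hence $(*)$ shows that every triple in $W$ is dead. It follows that disjoint pairs in $W$ have equal values \cite[Lemma~3.2]{KMM}. If $|W|\ge5$, all pairs in $W$ would have the same value, necessarily zero. So $|W|$ is $3$ or $4$.

Both $p$ and $q$ lie in the support of $\chi'$. This is clear if $|W|=3$. If $|W|=4$, the entries within $W$ already have zero row sums, so $\chi_{wp}=-\chi_{wq}$ for $w\in W$, and these are not all zero. Since $\chi'_{pq}=\chi'_W=0$, each of $p$ and $q$ has at least two neighbors in $W$. Thus $\{1,p\}$ and $\{2,q\}$ each have at least three neighbors and are not ears.

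For any edge $e\subset W$, condition $(*)$ now gives $\chi_{ep},\chi_{eq}\in\{0,-\alpha\}$. By \eqref{sum}, $(N-6)\chi_e=\chi_{ep}+\chi_{eq}$. So every edge in $W$ has the sign of $-\alpha$, although all triples in $W$ are dead. This is the desired contradiction.
\end{proof}

For an edge $e$, let $J(e)=\{j\notin e:\chi_{ej}\ne0\}$. If there are no ears, then $(*)$ says that $\chi_{ejk}=0$ for all distinct $j,k\in J(e)$.

\begin{lem}[No ears]\label{noears}
If $\chi$ has no ear, then $N=6$ and $|J(e)|\le2$ for every edge $e$.
\end{lem}

\begin{proof}
Fix an edge $e$ and write $J=J(e)$ and $\tau_j=\chi_{ej}$. By \eqref{sum},
\[
\sum_j\tau_j=(N-4)\chi_e\qquad\text{and}\qquad\sum_k\chi_{ejk}=(N-5)\tau_j .
\]
If $J$ contained every point outside $e$, the second equation would give $\tau_j=0$. If it omitted just one point $o$, we would get $\chi_{ejo}=(N-5)\tau_j$ for $j\in J$. Summing over $j$ would then give $0=(N-5)\tau_o=(N-5)(N-4)\chi_e$. Therefore $1\le|J|\le N-4$.

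Suppose $N\ge7$. Scale so that the largest absolute value of an entry is $1$, and let $\chi_e=1$. For distinct $j,k\in J$, the equation $\chi_{ejk}=0$ reads $\tau_j+\tau_k=1-\chi_{jk}\le2$. There are two cases.
\begin{itemize}
\item[(a)] If $|J|\ge2$, then $N-4=\sum\tau_j\le|J|\le N-4$. So $|J|\ge3$, every $\tau_j$ with $j\in J$ equals $1$, and $\chi_{jk}=-1$ on $J$.
\item[(b)] If $J=\{j\}$, then $N-4=\tau_j\le3$. So $N=7$ and all three pairs in $ej$ have value $1$.
\end{itemize}
In either case, after negating $\chi$ if necessary, some triangle $\{1,2,3\}$ has all its values equal to $1$. Each of its edges has some $\tau_j=3$ and so falls under (b). Thus $N=7$, and $\chi_{iw}+\chi_{i'w}=-1$ for $i<i'\le3<w$. This gives $\chi_{iw}=-\frac12$.

For an edge $e\subset\{4,5,6,7\}$ we now have $\chi_{e1}=\chi_{e2}=\chi_{e12}=\chi_e-1$, so $\chi_e=1$ by $(*)$. The sum of row $4$ is then an integer minus $\frac32$, which is not zero.
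\end{proof}

\begin{lem}[Six points]\label{six}
If $\chi$ has no ear, then it lies on a pair sphere or a matching sphere.
\end{lem}

\begin{proof}
We know that $N=6$. Relabel and scale so that $\chi_{123}=-1$ and no bisection has larger absolute value. For $i\le3<j$, let $x_{ij}$ be the value of the bisection obtained from $123|456$ by exchanging $i$ and $j$. The entries of this $3\times3$ array lie in $[-1,1]$ and sum to $1$. Call a row or column \emph{full} if its sum is $1$. Row $i$ is full exactly when $e=\{1,2,3\}\setminus\{i\}$ is dead, and column $j$ is full exactly when $\{4,5,6\}\setminus\{j\}$ is dead.

If row $i$ is not full, then $e$ is an edge and $i\in J(e)$. By Lemma~\ref{noears} the row has at most one nonzero entry $x_{ij}$. For such an entry $eij$ is dead, so column $j$ is full. The same holds with rows and columns exchanged.

If no row is full, all nonzero entries lie in full columns. The total sum shows that there is exactly one full column $j$, and $\chi$ lies on the pair sphere of $\{4,5,6\}\setminus\{j\}$. The case of no full column is symmetric.

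Otherwise we claim that one full row and one full column contain all the nonzero entries. This is clear if only one of each is full. By symmetry, suppose rows $1$ and $2$ are full. Row $3$ then has sum $-1$, so its only nonzero entry is a $-1$ in a full column. That column must be $(1,1,-1)$. The other two columns have the form $\pm(a,b,0)$ and are not both full, so $ab=0$. This proves the claim.

Call the row $1$ and the column $4$. The total sum gives $x_{14}=1$, and so $2\chi_{14}=x_{15}+x_{16}+x_{24}+x_{34}=0$. The pairs $\{2,3\}$ and $\{5,6\}$ are dead as well. The four entries outside row $1$ and column $4$ vanish, and they belong to the bisections that separate all three pairs. So $\chi$ lies on a matching sphere.
\end{proof}

Lemmas~\ref{test}, \ref{ear} and~\ref{six} give the following.

\begin{thm}[Characters in the second invariant]\label{invariant}
If the support of $\chi$ has at least six points and $\chi$ lies on no join, pair or matching sphere, then $[\chi]\in\Sigma^2(G)$.
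\end{thm}

For general $m$ we use the resolutions of iterated semidirect products of free groups studied by Cohen and Suciu \cite{CS}.

\begin{thm}[Large support]\label{large}
If the support of $\chi$ has more than $4m$ points, then $[\chi]\in\Sigma^m(G;\Z)$.
\end{thm}

\begin{proof}
Cover the support by vertex-disjoint stars in the graph of $\chi$, each with a center and at least one leaf, using as many stars as possible. Two leaves of one star can be adjacent only if it has no other leaves, since otherwise they could be split off. The set $X$ of all leaves has more than $2m$ elements.

Replace every puncture outside $X$ by a boundary circle. Join each leaf to the circle of its center by an arc, with all arcs disjoint. For $I\subset X$, let $R_I$ be the surface obtained by removing thin neighborhoods of the arcs of the leaves outside $I$. Let $\Gamma_I$ be the mapping class group of $R_I$ fixing its boundary and the points of $I$. The $\Gamma_I$ are subgroups of $\Gamma=\Gamma_X$, and $\Gamma$ is a central extension of $G$ by a free abelian group of finite rank.

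Order $X$. If $x$ is the largest element of $I$, the Birman sequence gives $\Gamma_I=F\rtimes\Gamma_{I\setminus x}$, where $F$ is the free group $\pi_1(R_I\setminus(I\setminus x),x)$. It has a basis consisting of a basis of $\pi_1(R_{\{x\}},x)$ and one loop $\gamma_{xx'}$ around each $x'\in I\setminus x$. We choose $\gamma_{xx'}$ inside $R_{\{x,x'\}}$, independently of $I$. Say that every element of this basis \emph{involves} $x$, and that $\gamma_{xx'}$ also involves $x'$.

In general, a group $F\rtimes Q$ with $F$ free acts on $\Z F=\Z[(F\rtimes Q)/Q]$ and on its augmentation ideal $I_F$. If $C$ is a free resolution for $Q$, then $(I_F\to\Z F)\otimes C$ is a free resolution for $F\rtimes Q$. Its basis consists of the elements $1\otimes c$ and $(\gamma-1)\otimes c$, where $\gamma$ and $c$ run over bases of $F$ and $C$. The construction is natural. Starting from any free resolution for $\Gamma_\emptyset$, we obtain one for $\Gamma$ in which a basis element of degree $i$ involves at most $2i$ leaves. The basis elements involving only leaves of $I$ span the complex induced from the resolution for $\Gamma_I$. Tensoring with the Novikov ring $\Lambda$ of $G$ gives complexes $D^I$ that compute $H_*(\Gamma_I;\Lambda)$ and satisfy $D^I\cap D^J=D^{I\cap J}$.

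We prove by induction on $|I|$ that $H_i(D^I)=0$ for $i<|I|/2$. If a boundary twist $z$ of $R_I$ has nonzero $\chi$-value, then $D^I$ is acyclic, because $z$ is central and so $z-1$ acts on the homology both as zero and invertibly. Assume therefore that $\chi$ kills all these twists. Let $x\in I$ have center $y$, and let $A$ consist of $y$ and its leaves outside $I$. Then $A$ is dead. No leaf $x'\in A$ is adjacent to $x$, since then $A$ would be the edge $\{y,x'\}$. Thus $\chi_{Ax}=\chi_{xy}\ne0$, and $D^{I\setminus x}$ is acyclic.

The subcomplex $D'=\sum_{x\in I}D^{I\setminus x}$ equals $D^I$ in degrees below $|I|/2$, so its homology surjects onto that of $D^I$ in those degrees. Consider the Mayer--Vietoris spectral sequence
\[
E^1_{pq}=\bigoplus_{J\subset I,\ |I\setminus J|=p+1}H_q(D^J)\ \Longrightarrow\ H_{p+q}(D').
\]
The column $p=0$ vanishes. If $p\ge1$ and $p+q<|I|/2$, then $q<|J|/2$, so $E^1_{pq}=0$ by induction. This completes the inductive step.

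Hence $H_i(\Gamma;\Lambda)=0$ for $i\le m$. In the Hochschild--Serre spectral sequence of $\Gamma\to G$, every row is a sum of copies of $H_*(G;\Lambda)$, so the lowest nonzero group $H_i(G;\Lambda)$ survives. Therefore $H_i(G;\Lambda)=0$ for $i\le m$, and Lemma~\ref{facts}(5) applies.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{A}, \ref{B} and~\ref{C}]
Theorems~\ref{complement} and~\ref{invariant} prove Theorem~\ref{C} and show that $\Sigma^2(G)=\Sigma^2(G;\Z)$. By Lemma~\ref{facts}(1), $\Sigma^m(G)=\Sigma^m(G;\Z)$ for all $m$. Theorem~\ref{A} now follows from Theorems~\ref{criterion} and~\ref{spheres}.

The bound in Theorem~\ref{B} is Theorem~\ref{large}, and it is attained by Lemmas~\ref{retracts} and~\ref{twisted}. Finally, if an integral character is supported in $A$, its kernel in $G$ is a split extension of its kernel in $G_A$ by a group of type $F$. So one kernel has type $FP_m$ exactly when the other does. Within the character sphere of $G_A$, the complements of $\Sigma^m(G)$ and $\Sigma^m(G_A)$ are therefore finite unions of rational great spheres with the same rational points, and hence they are equal.
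\end{proof}

\section{Resonance}\label{sec:resonance}

The example behind Theorem~\ref{D} comes from a Frobenius twist. Let $N=9$ and $X=\{1,\dots,5\}$, and put
\begin{gather*}
c(1)=(-1,1,1),\qquad c(2)=(1,-1,1),\qquad c(3)=(1,1,-1),\\
c(4)=(1,1,1),\qquad c(5)=(2,2,2).
\end{gather*}
Obtain $v(x)$ from $c(x)$ by multiplying the three coordinates by $1$, $10$ and $100$. For nonempty $B\subset X$, the sum $c(B)$ is nonzero with entries in $[-1,5]$, so $v(B)$ is regular. Let $\chi=\sum_x\chi^{x,v(x)}$.

\begin{lem}[Characteristic two]\label{two}
If $k$ has characteristic $2$, then $H^5(G_9;\K_\chi)\ne0$.
\end{lem}

\begin{proof}
By Lemma~\ref{rigid}, the representations $V_{v(1)},\dots,V_{v(4)}$ are all isomorphic to one self-dual representation $V$. Comparing traces, $V_{v(5)}$ is obtained from $V$ by squaring all matrix entries. Write $[ab]$ for the determinant of $a,b\in V$, and consider the $SL_2$-invariant polynomial
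\[
[ab][cz][dz]+[cd][az][bz].
\]
It is linear in each of $a,b,c,d$, and setting $a=b$ shows that it is nonzero. The coefficient of $z_1z_2$ is $2[ab][cd]=0$, so it is linear in $(z_1^2,z_2^2)$. It thus gives a nonzero invariant in $\bigotimes_xV_{v(x)}$, and Lemma~\ref{tensor} applies.
\end{proof}

\begin{lem}[Characteristic zero]\label{zero}
If $k=\Q$, then $H^i(G_9;\K_\chi)=0$ for all $i\le5$.
\end{lem}

\begin{proof}
By Lemma~\ref{tensor} we must show that $\V$ has no nonzero invariant. We first examine the graded pieces. Each $V_{v(B)}$ is irreducible with infinite image. No generator $T_k$ has trace zero, so the image does not normalize a torus. It is therefore Zariski dense in $SL_2$.

If $5\in B$, then $c(B)$ has $\ell^1$-norm at least $6$, with equality only for $B=\{5\}$. If $5\notin B$, the norm is at most $6$, with equality only for $B=\{1,2,3,4\}$. So for every partition $\pi$ other than $\pi_0=1234|5$, the traces of the $T_k$ show that the adjoint representation for the block containing $5$ differs from that for every other block. By Goursat's lemma, the Zariski closure of the image of $G_Y$ in $\prod_{B\in\pi}SL_2$ contains the factor of that block. Hence the piece indexed by $\pi$ has no invariants.

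Suppose that $\xi\in\V$ is a nonzero invariant. Its leading term must lie in the piece indexed by $\pi_0$, where $O_{\pi_0}=H^3(\operatorname{Conf}_4(\C);\K)$. The residue along a diagonal $z_x=z_{x'}$ is a $G_Y$-map from $\V$ to the analogous space in which $x$ and $x'$ are merged into one point with vector $v(x)+v(x')$. It is induced by the residue map on $Rj_*\K_\chi$. So it respects the filtrations, and acts by the usual residue on each $O_\pi$ for which $x$ and $x'$ share a block.

Write $\omega_{ab}=d\log(z_a-z_b)$. The six classes $\omega_{1a}\omega_{ab}\omega_{bc}$ with $\{a,b,c\}=\{2,3,4\}$ are dual, up to scalars, to the six iterated residues that merge $1$ with $a$, then with $b$, then with $c$. They therefore form a basis of the six-dimensional space $O_{\pi_0}$. It follows that some three of the points $1,2,3,4$ can be merged without killing $\xi$. Call the merged point $w'$ and the remaining one $w$, and let $\chi'$ be the resulting character on $\{w,w',5\}\cup Y$. By Lemma~\ref{tensor}, $H^3(G_7;\K_{\chi'})\ne0$.

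We now list the dead sets of $\chi'$ of size between $2$ and $5$, up to complement. The subsets of $\{w,w',5\}$ are dead. A set with exactly one point of $Y$ is living, by regularity. For $B\subset\{w,w',5\}$, the set $B\cup\{y_0,y_k\}$ is dead exactly when $c(B)_k=2$. The $k$-th coordinates of $c(w),c(w'),c(5)$ are $1,1,2$ or $-1,3,2$, so this means $B=\{5\}$ or $B=\{w,w'\}$. Thus the dead sets are represented by the subsets of $\{w,w',5\}$ and the sets $\{5,y,y'\}$ with $y,y'\in Y$. Define a character $\psi$ by
\begin{gather*}
\psi_{ww'}=-40,\qquad\psi_{w5}=\psi_{w'5}=-4,\\
\psi_{wy}=\psi_{w'y}=11,\qquad\psi_{5y}=2,\qquad\psi_{yy'}=-8.
\end{gather*}
It is negative on all these sets. Corollary~\ref{perturb}, applied to any four of the seven points, gives $[\chi']\in\Sigma^3(G_7)$. This contradicts Lemma~\ref{twisted}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
For small $s\ne0$, the cohomology of an arrangement complement with coefficients in the local system $e^{s\chi}$ is computed by cup product with $\chi$ \cite{ESV}. Choose $e^s$ transcendental. Then an integral class lies in $\mathcal R^{\le m}(P_n)$ exactly when $H^i(P_n;\K_\chi)\ne0$ for some $i\le m$, with $k=\Q$. When $\chi(\Delta)=0$, the K\"unneth formula lets us replace $P_n$ by $G$ in this condition.

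The proof of Theorem~\ref{complement} now shows that the closed set $\mathcal R^{\le2}(P_n)$ contains a dense subset of the complement of $\Sigma^2(P_n)$. The reverse inclusion is in \cite{PS}.

The character $\chi$ of this section lies outside $\Sigma^5(P_8)$ by Lemmas~\ref{two} and~\ref{twisted}, and outside $\mathcal R^{\le5}(P_8)$ by Lemma~\ref{zero}. For $n>8$, its pullback lies outside $\Sigma^5(P_n)$ by Theorem~\ref{B}. It also lies outside $\mathcal R^{\le5}(P_n)$, because $H^*(P_n;\R)$ is a free graded module over $H^*(P_8;\R)$.
\end{proof}

\end{document}
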